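\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,booktabs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hor}{Hor}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\inv}{inv}
\newcommand{\RZ}{\mathcal N}
\newcommand{\ZD}{\mathcal Z}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v^\top}
\newcommand{\guv}{(\gamma,\uu,\vv)}
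\newcommand{\one}{\mathbf 1}
\newcommand{\Ltimes}{\otimes^{\mathbf L}}

\title[Twisted and singular semi-Lie Hecke AFL]
{Twisted and singular semi-Lie arithmetic fundamental lemmas
for the full spherical Hecke algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The semi-Lie arithmetic fundamental lemma expresses an intersection number on a
unitary Rapoport--Zink space as the derivative of an orbital integral.
Evan Chen conjectured that it extends to every spherical Hecke function,
and proved this for regular semisimple orbits in dimension $n=2$.
We prove an identity that holds for all $n$ and goes past that conjecture in two directions.
It covers the twisted Fourier--Jacobi case, where the Hecke algebra is that of $\GL_n(E)$
and Zhiyu Zhang had treated the unit element.
It also covers singular vectors, including the zero vector, for which the intersection is improper.
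The proof combines a formula for the intersection of a Kudla--Rapoport divisor with an
arbitrary CM point and a rigidity theorem for functions on the non-split side.
We also prove Chen's large image conjecture for all $n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We fix an odd prime $p$, a $p$-adic field $F$ with residue field of size $q$,
and its unramified quadratic extension $E$.

\subsection{Brief history and motivation}
The arithmetic fundamental lemma (AFL) of W.~Zhang \cite{Zha12} is the local identity
at inert places in the trace formula approach to the arithmetic Gan--Gross--Prasad conjecture.
Liu \cite{Liu} introduced an equivalent semi-Lie version, attached to Fourier--Jacobi cycles.
Both are now theorems \cite{Zha21,MZ,ZZ1}.

The Fourier--Jacobi problem has a twisted form \cite{GGP}, in which $\U(V)\times\U(V)$
becomes $\U(V\otimes_FK)$ for a quadratic \'etale $F$-algebra $K$.
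Two such algebras are unramified.
The algebra $K=F\times F$ gives Liu's setting, and $K=E$ gives the group $\GL(V)$.
Z.~Zhang \cite{ZZ2} formulated and proved the AFL in the second case.

These results concern the unit element of the Hecke algebra.
Leslie proved the ordinary fundamental lemmas for all spherical functions \cite{Les23,Les25}.
Li, Rapoport and Zhang \cite{LRZ} constructed Hecke operators on Rapoport--Zink spaces,
conjectured the corresponding AFL, and proved it for $\U(1)\times\U(2)$;
see \cite{How26} for a parallel conjecture.
Chen \cite[Conjecture 1.2]{Chen} stated the semi-Lie version for $K=F\times F$.
He proved it for $n=2$ \cite[Theorem 1.12]{Chen} by computing both sides,
using two geometric statements from a paper then in preparation.

\subsection{Formulation}
Let $V^+$ and $V^-$ be the $E/F$-Hermitian spaces of dimension $n$
with and without a self-dual lattice.
We treat both unramified algebras $K$ together, according to Table~\ref{tab}.
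There $\RZ$ is the unitary Rapoport--Zink space of signature $(n-1,1)$,
$\RZ^{\GL}$ is its unpolarized version, and
$S_n(F)=\{\gamma\in\GL_n(E)\mid\gamma\bar\gamma=1\}$.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
 & Untwisted ($K=F\times F$) & Twisted ($K=E$)\\
\midrule
Group $G(V)$ & $\U(V)$ & $\GL(V)$\\
Operator $y$ attached to $g\in G(V)$ & $g$ & $gg^*$\\
Linear side $Y'$ & $S_n(F)$ & $\GL_n(F)$\\
Function $\phi$ attached to $f$ & $(\BC_{S_n}^{\eta^{n-1}})^{-1}(f)$ & $\BC(f)$\\
Ambient space & $\RZ\times\RZ$ & $\RZ^{\GL}$\\
Cycle attached to $g$ & graph of $g$ & $g\RZ$\\
\bottomrule
\end{tabular}
\medskip
\caption{The two unramified cases.}\label{tab}
\end{table}

Let $f$ lie in the spherical Hecke algebra $\mathcal H$ of $G(V^+)$, and let
$(g,u)\in G(V^-)\times V^-$.
The number $\Int((g,u),f)$ is the intersection number of the Kudla--Rapoport divisor
$\ZD(u)\subset\RZ$ with the translate under $f$ of the cycle attached to $g$.
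It is compared with a weighted orbital integral of $\phi$ at a point $\guv$ of
$Y'\times F^n\times(F^n)^\vee$.
Matching and the transfer factor $\omega$ are defined in \S\ref{s:match},
the orbital integral in \S\ref{s:orb}, and the intersection number in \S\ref{s:geo}.

\subsection{Results}

\begin{theorem}[Twisted and untwisted semi-Lie AFL for the full Hecke algebra]\label{main}
In both cases of Table~\ref{tab}, for every $n\ge1$, every $f\in\mathcal H$,
and all matching regular semisimple $(g,u)\in G(V^-)\times V^-$ and $\guv$,
\[ \Int((g,u),f)=-\frac{\omega\guv}{\log q}\,\partial\!\Orb(\guv,\phi). \]
\end{theorem}

The twisted case extends the theorem of \cite{ZZ2} to the whole Hecke algebra of $\GL_n(E)$.
The untwisted case is Chen's conjecture.
For $\langle u,u\rangle=1$ it is the inhomogeneous conjecture \cite[Conjecture 6.2.1]{LRZ}.
We do not assume that the Hecke operators of \cite{LRZ} commute.
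The theorem holds for every integral extension of the generic Hecke correspondence
in the sense of Definition~\ref{kernel}.

The second theorem removes the condition that $u$ be a cyclic vector.
The divisor may then contain horizontal components of the other cycle,
and the intersection may have infinitely many components.
In \S\ref{s:sing} we define its degree using a norm supplied by the period map.
We also define there a signed sum $\Orb^{\rm sing}$ of orbital integrals
over non-closed orbits with the invariants of $(g,u)$.

\begin{theorem}[Singular semi-Lie AFL for the full Hecke algebra]\label{sing}
In both cases, let $g\in G(V^-)$ be such that $y$ has distinct eigenvalues,
and let $u\in V^-$ be such that the Hermitian form on $E[y]u$ is nondegenerate.
(The vector $u=0$ is allowed.) Then for every $f\in\mathcal H$,
\[ \Int((g,u),f)=-\frac1{\log q}\left.\frac{d}{ds}\right|_{s=0}\Orb^{\rm sing}((g,u),\phi,s). \]
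\end{theorem}

Our analysis of the orbital side also settles \cite[Conjecture 1.4]{Chen},
which Chen proved for $n=2$.

\begin{theorem}[Large image]\label{image}
In the untwisted case, if $\partial\!\Orb(\guv,\phi)=0$ for all regular semisimple $\guv$
matching the non-split side, then $\phi=0$.
\end{theorem}

We do not treat $p=2$, ramified $K$, or singular pairs for which $y$ has a repeated eigenvalue.

The proof of Theorem~\ref{main} has three parts.
\begin{itemize}
\item Both sides are unchanged when $g$ is multiplied by an integral reflection along $u$.
\item For fixed $g$, their difference is a function of $u$ equal to minus its Fourier transform.
This rests on a formula for the intersection of $\ZD(u)$ with any CM point (Theorem~\ref{cm}).
It extends formulas for quasi-canonical lifts \cite{Gro,KR} and for maximal orders \cite{How12}.
\item A function on the non-split side with these two symmetries and bounded support
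is zero (Theorem~\ref{rigid}).
\end{itemize}
The use of the Weil representation and an uncertainty principle comes from
Beuzart-Plessis \cite{BP}, W.~Zhang \cite{Zha21} and Li--Zhang \cite{LZ}.
The separation into horizontal and vertical parts follows \cite{LZ}.
The reflections are related to the relative Cayley transform of \cite{Zha21}.
The main results that we quote are Theorem~\ref{leslie},
the facts (G1)--(G4) in \S\ref{s:geo}, and the untwisted AFL for the unit element.

\subsection{Roadmap}
Section~\ref{s:back} fixes notation.
Section~\ref{s:match} describes matching and proves the rigidity theorem.
Section~\ref{s:orb} treats the orbital side, and \S\ref{s:image} deduces Theorem~\ref{image}.
Sections~\ref{s:geo} and~\ref{s:cm} treat the geometric side.
Theorems~\ref{main} and~\ref{sing} are proved in \S\ref{s:proof} and \S\ref{s:sing}.

\section{General background}\label{s:back}

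\subsection{Notation}
Let $\varpi$ be a uniformizer of $F$, and write $E=F(\sqrt\varepsilon)$ with
$\varepsilon\in O_F^\times$.
Let $\breve F$ be the completed maximal unramified extension, $\mathbb F$ its residue field,
and $C$ its completed algebraic closure.
The valuation satisfies $v(\varpi)=1$, and $\eta(x)=(-1)^{v(x)}$ for $x\in E^\times$.

For a vector $u$ in a Hermitian space, put $Q(u)=\langle u,u\rangle$ and
$u^*=\langle\cdot,u\rangle$.
Fix a character $\psi$ of $F$ of conductor $O_F$.
Fourier transforms use the kernel $\psi(\Tr_{E/F}\langle u,u'\rangle)$ and the self-dual measure.

\subsection{Hecke algebras and base change}
We regard $f\in\mathcal H$ as a finitely supported function of the relative position
$\inv(\Lambda,L)$ of two $O_E$-lattices.
For a self-dual lattice $\Lambda$, put
\[
f(\Lambda,y)=
\begin{cases}
f(\inv(\Lambda,y\Lambda))&\text{(untwisted)},\\
\sum_{L=yL^\vee}f(\inv(\Lambda,L))&\text{(twisted)}.
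\end{cases}
\]
The second expression is the pushforward of $f$ along $g\mapsto gg^*$.

In the untwisted case, $\BC_{S_n}^{\eta^{n-1}}$ is the isomorphism of \cite[\S5]{Chen},
and $\phi$ is invariant under $\gamma\mapsto k\gamma\bar k^{-1}$ for $k\in\GL_n(O_E)$.
In the twisted case, $\BC$ squares the Satake parameters,
and $\phi$ is bi-invariant under $\GL_n(O_F)$.
In both cases $\phi$ has compact support.

\subsection{Generic elements}\label{ss:generic}
Let $V=V^\pm$. Call $g\in G(V)$ \emph{generic} if $y$ has distinct eigenvalues.
Then $B=E[y]$ is an \'etale algebra, and $B=A\otimes_FE$, where $A$ is its self-adjoint part.
Write $A=\prod A_i$ as a product of fields, and correspondingly
$B=\prod B_i$, $V=\bigoplus V_i$ and $u=\sum u_i$.
Let $A_i$ have uniformizer $\pi_i$, ramification index $e_i$ over $F$,
and residue field of size $q_i=q^{d_i}$.

Fix a generator $\delta$ of the different of $A/F$, and define $\xi\colon V\to A$ by
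\[ \langle au,u\rangle=\Tr_{A/F}(a\,\xi(u)/\delta)\qquad(a\in A). \]
Let $v_i(u)\in\mathbb Z\cup\{\infty\}$ be the normalized valuation of $\xi(u_i)\in A_i$.
Call $u$ \emph{regular} if $\xi(u)\in A^\times$.

The index $i$ is \emph{inert} if $B_i$ is a field, and \emph{split} otherwise.
For split $i$ we identify $(V_i,\xi)$ with $(A_i^2,ab)$.
Let $\Gamma\subset\U(V)\cap B$ be generated by the elements $(\pi_i,\pi_i^{-1})$ for split $i$.

For inert $i$ there are two Hermitian $B_i$-lines, distinguished by the sign
$\epsilon_i=(-1)^{v_i}$.
The lattices $V_i^{\ge r}=\{v_i\ge r\}$ satisfy
\begin{equation}\label{balls}
(V_i^{\ge r})^\vee=V_i^{\ge-1-r},\qquad
q_i^r\Vol(V_i^{\ge r})=
\begin{cases}1&\text{if }(-1)^r=\epsilon_i,\\ q_i^{-1}&\text{otherwise}.\end{cases}
\end{equation}
Since $d_i$ is odd, the sign of $V$ is $\prod\epsilon_i$.
Let $W_i$ be the line of sign $-\epsilon_i$, let $V^i=V_i^\perp$, and put
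$V^{(i)}=W_i\oplus V^i$. Its sign is opposite to that of $V$.
For a Schwartz function $\Psi$ on $V^{(i)}$ and $u=u_i+u^i\in V$ with $u_i\ne0$, define
\begin{equation}\label{M}
\mathsf M_i\Psi(u)=\frac1{1+q_i^{-1}}\sum_{r=0}^{v_i(u)}q_i^r\int_{W_i^{\ge r}}\Psi(x+u^i)\,dx .
\end{equation}

\subsection{Fourier eigenfunctions}
\begin{definition}[Series]
A \emph{series of sign $\pm$} is a finite sum of functions
$u\mapsto\sum_{\lambda\in\Gamma}\ell(\lambda)\Psi(\lambda u)$,
where $\ell$ is a polynomial on the free abelian group $\Gamma$
and $\Psi$ is a Schwartz function with $\widehat\Psi=\pm\Psi$.
\end{definition}
Such a sum is locally finite wherever the split components of $u$ are regular.
For compact $\Omega$, the volume of $\Omega\cap\lambda\Omega$ decays exponentially in $\lambda$.
So a series is locally integrable on $V$, and as a distribution it is a Fourier eigenfunction.

\begin{lemma}[Uncertainty principle]\label{unc}
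Let $U\subset U'$ be sums of some of the $V_i$, and let $A_U$ be the factor of $A$ belonging to $U$.
Let $D\ne0$ be locally integrable on $V$ and an eigenfunction of the partial
Fourier transform along $U'$.
\begin{enumerate}
\item If $U\ne0$ and $a\in A_U^\times$, then $D$ is not supported on the set where
$\langle au_U,u_U\rangle\in\varpi O_F$ and $\langle a^{-1}u_U,u_U\rangle\in O_F$.
\item If $D$ is supported on $Q(u_U)\in O_F$, then $D\cdot\one_{Q(u_U)\in\varpi O_F}$
is nonzero and is an eigenfunction of the partial Fourier transform along $U'\cap U^\perp$.
\end{enumerate}
\end{lemma}
\begin{proof}
Use the Weil representation of $\SL_2(A)$.
The upper unipotent $n(a)$ acts by $\psi(\langle au,u\rangle)$,
and the Weyl elements act by partial Fourier transforms, up to scalars.
Hence if $a\in A_U$ and $n(a)$ fixes $D$, so does the lower unipotent $n^-(a)$.

(1) Otherwise $D$ is fixed by $n(\varpi^{-1}aO_F)$ and $n^-(a^{-1}O_F)$.
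These generate a conjugate of $\SL_2(F)$ containing $n(aF)$.
So $D$ is supported on the null set $\langle au_U,u_U\rangle=0$, a contradiction.

(2) The function $D$ is fixed by $\SL_2(O_F)\subset\SL_2(A_U)$.
It is therefore an eigenfunction along $U$, and so along $U'\cap U^\perp$.
The cutoff preserves the latter property.
The function after the cutoff is $q^{-1}\sum_{b\in\varpi^{-1}O_F/O_F}n(b)D$.
The span of $D$ under the maximal compact subgroup generated by $n(\varpi^{-1}O_F)$ and
$n^-(\varpi O_F)$ is a quotient of the permutation module on $\mathbb P^1(\mathbb F_q)$.
Our sum is the image of the sum of all points but one.
That element generates the permutation module, so its image is not zero.
\end{proof}

\section{Matching and rigidity}\label{s:match}

\subsection{Regular semisimple elements and matching}
A pair $(g,u)\in G(V)\times V$ is \emph{regular semisimple} if $u$ is cyclic for $y$.
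For generic $g$, this says that $u$ is regular.
A triple $\guv$ is regular semisimple if $\uu$ and $\vv$ are cyclic for $\gamma$.
The two \emph{match} if $y$ and $\gamma$ have the same characteristic polynomial and
$\langle y^ju,u\rangle=\vv\gamma^j\uu$ for all $j$.
The transfer factor is
\[ \omega\guv=\eta\big(\det(\uu,\gamma\uu,\dots,\gamma^{n-1}\uu)\big). \]
We record the invariants of $(g,u)$ by
\[ P(T)=\det(T-y),\qquad R(T)=\langle y(T-y)^{-1}u,u\rangle. \]
Note that $R(0)=-Q(u)$.
The pair is regular semisimple exactly when the polynomials $P$ and $PR$ are coprime.

\subsection{Moves}
\begin{definition}[Move]
Let $(g,u)$ and $\guv$ match, with $Q=Q(u)\in O_F$.
Choose $b\in O_E$ with $1+bQ\in O_E^\times$, and put $k=1+buu^*$ and $\mathbf k=1+b\uu\vv$.
The corresponding \emph{move} keeps $u$, $\uu$, $\vv$ and replaces $g,\gamma$ by $g',\gamma'$, where
\begin{align*}
g'&=g(k^*)^{-1}k,&\gamma'&=\mathbf k\gamma\bar{\mathbf k}^{-1},
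 &c&=(b-\bar b)/(1+\bar bQ)&&\text{(untwisted)},\\
g'&=kg,&\gamma'&=\gamma\bar{\mathbf k}\mathbf k,
 &c&=b+\bar b+b\bar bQ&&\text{(twisted)}.
\end{align*}
We call $c$ the \emph{parameter} of the move. Note that $1+cQ$ is a unit.
\end{definition}

\begin{lemma}[Effect of a move]\label{move}
A move preserves regular semisimplicity, matching and $\omega$. The new invariants satisfy
\[ P'=P\cdot(1-cR),\qquad P'R'=(1+cQ)\,PR. \]
There is always a move for which $c$ is a unit and $g'$ is generic.
\end{lemma}
\begin{proof}
The triple $(y',u,u^*)$ is $\GL(V)$-conjugate to $(y(1+cuu^*),u,u^*)$, and likewise for $\gamma'$.
The formulas follow from those for the determinant and inverse of a rank one perturbation.
The operators $\mathbf k$ and $\bar{\mathbf k}$ multiply $\uu$ by units and are trivial modulo $E\uu$.
So $\gamma'^j\uu$ is a unit multiple of $\gamma^j\uu$ modulo the earlier vectors,
and $\omega$ is unchanged.

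Infinitely many units $c$ occur.
In the untwisted case, take $b\in\sqrt\varepsilon\,O_F^\times$.
In the twisted case, every $c\in O_F$ with $1+cQ\in O_F^\times$ occurs,
by surjectivity of the norm and trace; here we use $q\ge3$.
Finally, $P$ and $PR$ are coprime, so $P-cPR$ is separable for all but finitely many $c$.
\end{proof}

\subsection{The rigidity theorem}
\begin{theorem}[Rigidity]\label{rigid}
Let $D$ be a function on regular semisimple pairs in $G(V^-)\times V^-$. Assume that:
\begin{enumerate}
\item on the support of $D$, we have $Q(u)\in O_F$ and the valuations of the eigenvalues of $y$
are bounded;
\item $D$ is invariant under moves;
\item for generic $g$, the function $D(g,\cdot)$ is a series of sign $-$.
\end{enumerate}
Then $D=0$.
\end{theorem}
\begin{proof}
Let $\Sigma$ be the set of generic $g$ with $D(g,\cdot)\ne0$.
By Lemma~\ref{move} it is enough to show that $\Sigma$ is empty. Suppose it is not.
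When $D(g,u)\neq0$, we write $g'\in\Sigma$ for the result of a move
as in the last assertion of that lemma.

For $\rho>0$, let $|\cdot|_\rho$ be the Gauss norm on the circle $|T|=\rho$.
Let $V_\rho$ be the part of $V^-$ on which the eigenvalues of $y$ have absolute value $\rho$.
We use the non-archimedean Mittag-Leffler decomposition.
Split a rational function into its polar part inside the circle,
its polar parts in the residue discs on the circle, and the rest.
Then its norm is the largest of the norms of these pieces.

\emph{Step 1: one circle.}
Let $\rho\in q^{\mathbb Z}$, with $\rho=1$ in the untwisted case, and let $\Sigma'\subset\Sigma$.
Suppose that for each $g\in\Sigma'$ we have a nonzero cutoff $D'$ of $D(g,\cdot)$ such that:
\begin{itemize}
\item $D'$ is a Fourier eigenfunction along a sum of the $V_i$ containing $V_\rho$;
\item if $D'(u)\ne0$, then $|R|_\rho\le1$, and $g'\in\Sigma'$ provided $|1-cR|_\rho=1$.
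\end{itemize}
We claim that $V_\rho$ contains a self-dual lattice for all $g\in\Sigma'$.

Rescale $T$ and $y$ so that $\rho=1$, and rescale $P$ to have norm $1$.
Decompose $V_\rho=\bigoplus V_{\mathfrak m}$ according to the maximal ideals
$\mathfrak m\ni\varpi$ of $O_E[T,T^{-1}]$.
Adjunction permutes these ideals, and those that are not fixed contribute hyperbolic spaces.
So if the claim fails, some fixed $\mathfrak m$ has $V_{\mathfrak m}$ non-split.
Keep this $\mathfrak m$.
Among the $g\in\Sigma'$ with $V_{\mathfrak m}$ non-split,
choose one with $\dim V_{\mathfrak m}$ minimal.

By Lemma~\ref{unc}(1) with $a=1$, there is a regular $u$ with $D'(u)\ne0$ and
$Q(u_{\mathfrak m})\notin\varpi O_F$.
The polar part of $R$ at $\mathfrak m$ takes the value $-Q(u_{\mathfrak m})$ at $T=0$.
Hence the reduction $\bar R$ has a pole at $\mathfrak m$.
It follows that $|1-cR|_1=1$, so $g'\in\Sigma'$.
Moreover $\bar P'=\bar P\,(1-\bar c\bar R)$ vanishes at $\mathfrak m$ to lower order than $\bar P$,
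so $\dim V_{\mathfrak m}$ has decreased.

On the other hand, let $P_{\mathfrak m}$ be the monic factor of $P$ belonging to $\mathfrak m$.
The Gram determinant of the basis $y^ju_{\mathfrak m}$ of $V_{\mathfrak m}$ is a unit times the
resultant of $P_{\mathfrak m}$ and $PR$.
So its valuation is the $O_E$-length of
\[ \big(O_E[T]/(P,PR)\big)_{\mathfrak m}. \]
By Lemma~\ref{move}, the ideal $(P,PR)$ is not changed by the move.
So $V_{\mathfrak m}$ is still non-split for $g'$.
This contradicts minimality and proves the claim.

\emph{Step 2: the untwisted case.}
Let $\Sigma'$ be the subset of $\Sigma$ where $|P|_1$ is maximal; it exists by (1).
For $g\in\Sigma'$ and $D(g,u)\ne0$ we have $|P'|_1\le|P|_1$, so $|R|_1\le1$.
Thus Step 1 applies with $D'=D(g,\cdot)$ and $\rho=1$.
The orthogonal complement of $V_\rho$ is hyperbolic.
So $V^-$ has a self-dual lattice, which is absurd.

\emph{Step 3: the twisted case.}
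Now $y$ is self-adjoint and the $V_\rho$ are mutually orthogonal.
The Mittag-Leffler decomposition gives
\begin{gather}
|1-cR|_\rho\ge|1+cQ(u_{\ge\rho})|,\label{ml1}\\
|R|_\rho\le1\implies|\langle y^ju_\rho,u_\rho\rangle|\le\rho^j
\quad\text{for all }j\in\mathbb Z.\label{ml2}
\end{gather}
For \eqref{ml1}, discard the poles inside the circle and evaluate at $0$.
For \eqref{ml2}, expand the polar part on the circle at $0$ and at $\infty$.

By (1), the eigenvalues occurring in $\Sigma$ have finitely many absolute values
$\rho_1<\dots<\rho_m$.
Let $\Sigma_l$ be the subset of $\Sigma$ where $(|P|_{\rho_1},\dots,|P|_{\rho_l})$
is lexicographically maximal.
Let $D_l$ be the cutoff of $D(g,\cdot)$ to the set where
$Q(u_{\rho_j})\in\varpi O_F$ for all $j<l$.

Let $g\in\Sigma_l$ and $D_l(u)\ne0$.
As $1+cQ(u)$ is a unit, \eqref{ml1} gives $|P'|_{\rho_j}\ge|P|_{\rho_j}$ for all $j\le l$.
By maximality these are equalities.
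So $g'\in\Sigma_l$ and $|R|_{\rho_l}\le1$, and \eqref{ml2} gives $Q(u_{\rho_l})\in O_F$.
By Lemma~\ref{unc}(2) and induction on $l$, the function $D_l$ is nonzero
and is a Fourier eigenfunction along $V_{\ge\rho_l}$, for every $g\in\Sigma_l$.

If $\rho_l\in q^{\mathbb Z}$, Step 1 shows that $V_{\rho_l}$ has a self-dual lattice.
Otherwise write $\rho_l=q^{-\theta}$, and let $a=\varpi^{-\lfloor\theta\rfloor}y$ on $U=V_{\rho_l}$.
By \eqref{ml2}, on the support of $D_l$ we have
$v(\langle au_U,u_U\rangle)>0$ and $v(\langle a^{-1}u_U,u_U\rangle)>-1$.
So $U=0$ by Lemma~\ref{unc}(1).
Taking $g\in\Sigma_m$, we again find a self-dual lattice in $V^-$.
\end{proof}

\section{The weighted orbital integral}\label{s:orb}

\subsection{Definition}
We write the orbital integral of $\phi\otimes\one_{O_F^n\times(O_F^n)^\vee}$ as a sum over lattices:
\[ \Orb(\guv,\phi,s)=\sum_{\substack{\Lambda=hO_F^n\\ \uu\in\Lambda,\ \vv\in\Lambda^\vee}}
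\phi(h^{-1}\gamma h)\,(-q^{-s})^{v(\det h)}. \]
This is the normalization used in the calculations of \cite{Chen}.
Its derivative at $s=0$ is $\partial\!\Orb$.
On the unitary side, put
\[ \Orb((g,u),f)=\sum_{\Lambda=\Lambda^\vee}f(\Lambda,y)\one_\Lambda(u). \]
This sum is empty on $V^-$.
Both sums are invariant under moves, term by term,
because $k$ and $\mathbf k$ preserve the $O_E$-span of every lattice that contributes.

\begin{theorem}[Leslie]\label{leslie}
For matching regular semisimple $(g,u)\in G(V^\pm)\times V^\pm$ and $\guv$ with $Q(u)=1$,
\begin{equation}\label{FL}
\omega\guv\Orb(\guv,\phi,0)=\Orb((g,u),f).
\end{equation}
\end{theorem}
When $Q(u)=1$, the two sums are orbital integrals for $\GL_{n-1}(F)$ and $\U(u^\perp)$.
The untwisted case is the inhomogeneous form of the main theorem of \cite{Les23};
see \cite[\S3]{LRZ}.
The twisted case is the Jacquet--Rallis identity for the Hecke algebra proved in \cite{Les25}.

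\subsection{Reduction to the torus}
Let $g$ be generic.
Identify $F^n$ with $A$ so that $O_F^n=O_A$, and identify its dual with $A$ by $\Tr(ab/\delta)$.
Let $\gamma$ be multiplication by $y$.
Then $(\gamma,a,b)$ matches $(g,u)$ exactly when $ab=\xi(u)$.
On $A^\times$, write $\eta$ and $|\cdot|$ for the compositions with the norm to $F$.
We have $\omega(\gamma,a,b)=\omega_0\eta(a)$ for a sign $\omega_0$. Put
\[ J(ab,s)=\omega_0\,\eta(a)\,|a/b|^{-s/2}\Orb((\gamma,a,b),\phi,s). \]
The lattices with $\phi(h^{-1}\gamma h)\ne0$ are stable under a fixed order of $A$,
so they form finitely many $A^\times$-orbits. Hence
\begin{equation}\label{torus}
J(\xi,s)=\int_{ab=\xi}\Phi_s(a,b)\,\eta(a)\,|a/b|^{-s/2}\,d^\times a ,
\end{equation}
where $\Vol(O_A^\times)=1$ and $\Phi_s$ is a finite combination of functions
$\one_{\Lambda\times\Lambda^\vee}$ with coefficients in $\mathbb Q[q^{\pm s}]$.
In particular $\widehat\Phi_s=\Phi_s$ for the Fourier kernel $\psi(\Tr((ab'+a'b)/\delta))$.

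\subsection{Calculation in rank one}
Fix an inert index $i$.
In this subsection only, we drop it from $A_i$, $q_i$, $\pi_i$ and $\mathsf M_i$,
and $v$ is the normalized valuation of $A_i$.
For a Schwartz function $\Phi$ on $A^2$ and $j=0,1$, put
\[ J_j\Phi(\xi)=\int_{ab=\xi}\Phi(a,b)\,(-1)^{v(a)}\Big(\frac{v(b)-v(a)}2\Big)^jd^\times a . \]
Let $J_j^\epsilon\Phi$ be its pullback along $\xi$ to the Hermitian line of sign $\epsilon$.

\begin{lemma}[Fourier transform in rank one]\label{rankone}
Let $\mathsf R$ be either $J_0^\epsilon$ or $J_1^\epsilon-\mathsf MJ_0^{-\epsilon}$.
Then $\mathsf R\Phi$ extends to a Schwartz function, and
$\mathsf R\widehat\Phi=\epsilon\,\widehat{\mathsf R\Phi}$.
\end{lemma}
\begin{proof}
We may average $\Phi$ under $(a,b)\mapsto(ta,b/t)$ for $t\in O_A^\times$.
The invariant functions are spanned by two families. In both we write $m=k+l$.

The first family consists of $\Phi=\chi(ab)\one_{v(a)=k,\,v(b)=l}$,
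where $\chi$ has conductor exponent $r>0$ and $\chi(\pi)=1$.
Then $\widehat\Phi$ is supported on $v(a)=-l-r$, $v(b)=-k-r$.
So $J_1=\frac{l-k}2J_0$ on both $\Phi$ and $\widehat\Phi$, and $\mathsf MJ_0$ kills both.
The assertion for $J_0$ is the Hasse--Davenport relation:
the Gauss sum of $\chi\circ N_{B/A}$ is $(-1)^r$ times the square of that of $\chi$.

The second family consists of $\Phi_{k,l}=\one_{v(a)\ge k,\,v(b)\ge l}$,
with $\widehat\Phi_{k,l}=q^{-m}\Phi_{-l,-k}$.
Write $\one_r$ for the indicator function of $v(\xi)\ge r$.
If $\epsilon=(-1)^m$, then
\[ J_0^\epsilon\Phi_{k,l}=(-1)^k\one_m,\qquad J_0^{-\epsilon}\Phi_{k,l}=0,\qquad
J_1^\epsilon\Phi_{k,l}=\tfrac{l-k}2(-1)^k\one_m, \]
and the lemma follows from \eqref{balls}.

Let $\epsilon=-(-1)^m$. Then $J_0^\epsilon$ kills $\Phi_{k,l}$ and its transform.
Let $\mu_r$ be the volume of $\{v(\xi)\ge r\}$ in the line of sign $-\epsilon$.
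Summing in pairs gives
\[ J_1^\epsilon\Phi_{k,l}=(-1)^k\max\Big(0,\frac{v(\xi)-m+1}2\Big)
=\frac{(-1)^k}{1+q^{-1}}\sum_{r\ge m}q^r\mu_r\one_r . \]
By Fourier inversion we may assume $m\ge0$. Subtracting \eqref{M}, we get
\[ \mathsf R\Phi_{k,l}=-\frac{(-1)^kq^{-m}}{1+q^{-1}}\sum_{r=0}^{m-1}q^r\one_r,\qquad
\mathsf R\widehat\Phi_{k,l}=\frac{(-1)^lq^{-m}}{1+q^{-1}}\sum_{r=-m}^{-1}q^r\mu_r\one_r . \]
By \eqref{balls}, the transform of $q^r\one_r$ is $q^{-1-r}\mu_{-1-r}\one_{-1-r}$.
This proves the lemma.
\end{proof}

\subsection{The value and the derivative at $s=0$}
In the untwisted case, the next statement is \cite[Conjecture 7.3]{Chen}.
The reduction to unit vectors is the argument of \cite{BP,Les25}.

\begin{proposition}[Semi-Lie fundamental lemma]\label{semiFL}
The identity \eqref{FL} holds without the condition $Q(u)=1$.
\end{proposition}
\begin{proof}
Both sides vanish unless $Q(u)\in O_F$. After a move we may assume that $g$ is generic.
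By \eqref{torus} and Lemma~\ref{rankone}, the difference of the two sides,
as a function of $u\in V^\pm$, is a series of sign $\pm$.
It is invariant under $O_E^\times$, so by Theorem~\ref{leslie} it is supported on
$Q(u)\in\varpi O_F$. Lemma~\ref{unc}(1) shows that it is zero.
\end{proof}

For regular semisimple $(g,u)\in G(V^-)\times V^-$, let $\mathcal A(g,u)$ be the right-hand side
of Theorem~\ref{main}.
It does not depend on the choice of matching triple, since the value at $s=0$ vanishes.

\begin{proposition}[Shape of the derivative]\label{ana}
For generic $g\in G(V^-)$, the function $\mathcal A(g,\cdot)$ differs by a series of sign $-$ from
\[ \Hor(g,\cdot)=\sum_{i\ \mathrm{inert}}d_i
\sum_{\Lambda=\Lambda^\vee\subset V^{(i)}}f(\Lambda,y)\,\mathsf M_i\one_\Lambda . \]
\end{proposition}
\begin{proof}
We have $\mathcal A(g,u)=-\partial_sJ(\xi(u),0)/\log q$. Differentiate \eqref{torus}.
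Over the split factors, the integral is a compact average followed by a sum over $\Gamma$.
By Lemma~\ref{rankone}, differentiating $\Phi_s$ gives a series of sign $\prod\epsilon_i=-1$.
Differentiating $|a_i/b_i|^{-s/2}$ for split $i$ gives such a series with linear $\ell$,
plus a multiple of $J(\xi(u),0)=0$.

For inert $i$, differentiating $|a_i/b_i|^{-s/2}$ replaces $J_0$ by $d_iJ_1$ in that factor.
By Lemma~\ref{rankone}, the result differs by a series of sign $-$ from
$d_i\mathsf M_i$ applied to the function $J(\xi(\cdot),0)$ on $V^{(i)}$.
By Proposition~\ref{semiFL}, that function is $\sum_\Lambda f(\Lambda,y)\one_\Lambda$.
\end{proof}

\section{Large image}\label{s:image}

\begin{proof}[Proof of Theorem~\ref{image}]
Let $g\in\U(V^+)$ be generic, and let $u\in V^+$ have one inert component $u_i$ equal to zero
and all other components regular.
Apply Proposition~\ref{ana} on the non-split space $W_i\oplus V^i$,
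at $w+u$ with $w\in W_i$ small.
By \eqref{M}, the result is an affine function of $v_i(w)$ with slope $\frac{d_i}2\Orb((g,u),f)$.
So the hypothesis implies
\begin{equation}\label{vanish}
\Orb((g,u),f)=0\quad\text{for all such }(g,u).
\end{equation}

Suppose $f\ne0$. Relative positions are sequences $\mu_1\ge\dots\ge\mu_m\ge0$,
with $m=\lfloor n/2\rfloor$.
Let $\mu$ be the lexicographically largest one with $f(\mu)\ne0$.
Write $n=2k+n_0$ with $n_0\in\{1,2\}$, and let $V^+=U_0\oplus U_1$, where $U_1$ is a sum of
$k$ hyperbolic planes.
Take a generic $g=g_0\oplus g_1$, where $g_1$ is diagonal with eigenvalues of valuations
$\pm\mu_1,\dots,\pm\mu_k$.
If $n_0=2$, choose an orthogonal basis $w_1,w_2$ of $U_0$ with $Q(w_1)=-Q(w_2)=\varpi^{\mu_m}$,
and let $g_0=\operatorname{diag}(z_1,z_2)$ with $z_1-z_2$ a unit.
Let $u'$ be a regular vector in the standard lattice of $U_1$.

By Mazur's inequality, $\inv(\Lambda,g\Lambda)$ dominates the valuations of the eigenvalues.
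So if $f(\Lambda,g)\ne0$, its first $k$ entries are $\mu_1,\dots,\mu_k$.
If $n$ is odd, take $u=u'$. If $n$ is even and $\mu_m=0$, take $u=w_1+u'$.
In these cases only the position $\mu$ contributes, and it does occur.
This contradicts \eqref{vanish}.

Let $n$ be even and $\mu_m>0$.
By the Hodge--Newton decomposition \cite{KV}, a contributing lattice is a sum
$\Lambda_0\oplus\Lambda_1$, where $\Lambda_1$ has position $(\mu_1,\dots,\mu_k)$.
If $w$ generates $\Lambda_0\cap Ew_1$, then $g_0=z_2+(z_1-z_2)ww^*/Q(w)$.
So $\Lambda_0$ has position $v(Q(w))$.
Subtract \eqref{vanish} for $\varpi^{-1}w_1+u'$ from \eqref{vanish} for $w_1+u'$.
Only lattices in which $w_1$ is primitive remain, and we obtain a positive multiple of $f(\mu)$.
This is again a contradiction.
\end{proof}

\section{The geometric side}\label{s:geo}

\subsection{Rapoport--Zink spaces}
The space $\RZ$ over $\Spf O_{\breve F}$ classifies principally polarized strict formal
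$O_F$-modules $X$ with an $O_E$-action of signature $(n-1,1)$ and a framing by a fixed
supersingular object $\mathbb X$.
It is closed in the space $\RZ^{\GL}$, where there is no polarization
and the framing has arbitrary height.
Both spaces are formally smooth.

Let $\mathcal E$ be the canonical lift of the object $\mathbb E$ of signature $(1,0)$.
Then $V^-=\Hom^\circ_{O_E}(\mathbb E,\mathbb X)$, and $\ZD(u)\subset\RZ$ is the locus where $u$
lifts to a homomorphism $\mathcal E\to X$. We use the following facts.
\begin{enumerate}
\item[(G1)] For $u\ne0$, $\ZD(u)$ is a Cartier divisor, empty unless $Q(u)\in O_F$.
For a lattice $L$ of full rank, $\ZD(L)=\bigcap_{u\in L}\ZD(u)$ is a proper scheme
\cite{KR}, \cite[\S2]{LZ}.
\item[(G2)] The scheme $\RZ_{\rm red}$ is a locally finite union of smooth projective varieties
$\mathcal V(L)$, indexed by the vertex lattices $L\subset L^\vee\subset\varpi^{-1}L$.
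For $z\in\RZ(\mathbb F)$, the module $L=\Hom_{O_E}(\mathbb E,X_z)$ is a vertex lattice and
$z\in\mathcal V(L)$ \cite{VW,KR}.
\item[(G3)] For a coherent sheaf $\mathcal G$ on $\mathcal V(L)$, the function
$u\mapsto\chi(\mathcal G\Ltimes\mathcal O_{\ZD(u)})$ extends to a Schwartz function
$\Psi_{\mathcal G}$, and $\widehat\Psi_{\mathcal G}=-\Psi_{\mathcal G}$ \cite[Theorem 6.4.9]{LZ}.
\item[(G4)] The period maps from the generic fibres of $\RZ$ and $\RZ^{\GL}$ to
$\mathbb P=\mathbb P(V^-\otimes_E\breve F)$ and $\mathbb P\times\mathbb P$ are \'etale.
The fibre through $z$ is the set of self-dual lattices, respectively of all lattices,
in the Hermitian space spanned by $\Lambda_z=\Hom_{O_E}(T\mathcal E,TX_z)$ \cite[Chapter 5]{RZ}.
\end{enumerate}

\subsection{Intersection numbers}
Let $\mathcal M$ be $\RZ$ in the untwisted case and $\RZ^{\GL}$ in the twisted case.
Let $\mathcal I_N\subset\mathcal M\times\mathcal M$ be the locus where the quasi-isogeny
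given by the two framings, and its inverse, become homomorphisms after multiplication by $\varpi^N$.
It is proper over each factor.
Its generic fibre is a disjoint union of finite \'etale Hecke correspondences $T_\mu$,
where $\mu$ is the relative position of the two Tate modules.

\begin{definition}[Hecke kernel]\label{kernel}
A \emph{kernel} for $f$ is a $\mathbb Q$-linear combination $\mathcal T_f$ of
$G(V^-)$-equivariant bounded complexes on $\mathcal M\times\mathcal M$ with two properties.
Their cohomology sheaves are coherent and killed by a power of the ideal of some $\mathcal I_N$.
The multiplicity of $\mathcal T_f$ along each $T_\mu$ is $f(\mu)$.
\end{definition}

One example is $\sum f(\mu)\mathcal O_{\overline T_\mu}$, formed with the flat closures.
Others come from composing, in any order, pullbacks and pushforwards through regular
Rapoport--Zink spaces of parahoric level.
These include the operators of \cite[\S5]{LRZ} that are used in \cite{Chen}.

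Fix a kernel. For $g\in G(V^-)$ define, on $\RZ$,
\[ \mathcal F_g=L(\mathrm{id},g)^*\mathcal T_f\ \text{ (untwisted)},\qquad
\mathcal F_g=R\mathrm{pr}_{1*}L(\mathrm{id}\times g)^*\mathcal T_f\ \text{ (twisted)}, \]
where $\mathrm{id}\times g$ maps $\RZ\times\RZ$ to $\mathcal M\times\mathcal M$.
For regular semisimple $(g,u)$, put
\[ \Int((g,u),f)=\chi\big(\RZ,\mathcal F_g\Ltimes\mathcal O_{\ZD(u)}\big). \]
By the projection formula, this is the number of \cite{Chen} in the untwisted case.

\begin{lemma}[Finiteness and invariance]\label{geomove}
The number $\Int((g,u),f)$ is finite and satisfies conditions (1) and (2) of Theorem~\ref{rigid}.
\end{lemma}
\begin{proof}
On the preimage of $\mathcal I_N$, the quasi-isogenies $\varpi^Ng^{\pm1}$ are homomorphisms,
and so are their adjoints.
So $\varpi^{2N}y^{\pm1}$ lift to endomorphisms of $X$.
Together with (G1), this gives finiteness and (1).

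On $\ZD(u)$, both $u$ and $u^*$ lift. Hence $k$ and $k^*$ lift to automorphisms of $X$.
So $(k^*)^{-1}k$ in the untwisted case, and $k$ in the twisted case,
restrict to the identity on the formal subscheme $\ZD(u)\subset\mathcal M$.
As $\mathcal T_f$ is equivariant, a move does not change its derived pullback to $\ZD(u)$,
respectively to $\ZD(u)\times\RZ$. This gives (2).
\end{proof}

\subsection{Horizontal and vertical parts}
Let $g$ be generic, and write $V=V^-$.
A \emph{CM point} is a point $z\in\RZ(O_C)$ to which some order of $B$ lifts.
Equivalently, its period is an eigenline of $y$.
It is then defined over a finite extension of $\breve F$.
Let $m_z(u)\in[0,\infty]$ be the valuation at $z$ of a local equation of $\ZD(u)$.

\begin{proposition}[Shape of the intersection number]\label{geo}
There is a finite $\mathbb Q$-linear combination $\mathcal G$ of coherent sheaves on varieties
$\mathcal V(L)$ such that, for regular $u$,
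\begin{equation}\label{decomp}
\Int((g,u),f)=\sum_{z\ \mathrm{CM}}f(\Lambda_z,y)\,m_z(u)
+\sum_{\lambda\in\Gamma}\Psi_{\mathcal G}(\lambda u).
\end{equation}
The first sum involves finitely many $\Gamma$-orbits, and the second is a series of sign $-$.
\end{proposition}
\begin{proof}
Let $\mathcal C\subset\RZ$ be the locus where $\mathfrak o=O_E[\varpi^{2N}y]$ lifts.
After enlarging $N$, we may assume that $\mathfrak o$ is an order.
The complex $\mathcal F_g$ is $\Gamma$-equivariant and supported on $\mathcal C$.
The $\mathfrak o$-stable vertex lattices form finitely many free $\Gamma$-orbits,
and by (G2) their varieties cover $\mathcal C_{\rm red}$.

The special fibre of $\mathcal C$ is a scheme.
Otherwise there is a map $\Spf\mathbb F[[\tau]]\to\mathcal C$ that does not kill
an ideal of definition.
Decompose the isocrystal of the resulting $p$-divisible group according to the field factors of $B$.
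On each summand a field of degree equal to the height acts,
so the summand is isoclinic at the generic point.
By Grothendieck's specialization theorem, its slope is the same as at the closed point.
The group is therefore isoclinic, and so isogenous to a constant one \cite{OZ}.
Hence the map factors through some $\ZD(L)$ with $L$ of full rank. This contradicts (G1).

By (G4), the generic fibre of $\mathcal C$ is discrete.
So it consists of finitely many $\Gamma$-orbits of CM points.
We compute the multiplicity of $\mathcal F_g$ at such a point $z$.
Near each point of the intersection, the period maps identify the intersection problem with
that of the diagonal and the graph of $y^{\pm1}$ in $\mathbb P\times\mathbb P$.
These are transversal, because the eigenvalues are distinct.
In the untwisted case, there is one point over $z$, and it lies on $T_\mu$ for
$\mu=\inv(\Lambda_z,y\Lambda_z)$.
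In the twisted case, the points over $z$ are the lattices $L$ that are self-dual for
$\langle y^{-1}\cdot,\cdot\rangle$, and $\mu=\inv(\Lambda_z,L)$.
In both cases the multiplicity is $f(\Lambda_z,y)$.

Now work in the Grothendieck group of $\Gamma$-equivariant coherent sheaves
supported on $\mathcal C$.
Subtract from $[\mathcal F_g]$ the normalized horizontal curves, with these multiplicities.
The remainder is represented by sheaves killed by a power of $\varpi$,
hence by sheaves on $\mathcal C_{\rm red}$.
By d\'evissage it has the form $\sum_{\lambda\in\Gamma}\lambda[\mathcal G]$.
Intersect with $\ZD(u)$ and apply (G3).
\end{proof}

\section{Intersection numbers at CM points}\label{s:cm}

\subsection{Parametrization}
Let $z$ be a CM point and $X=X_z$.
Up to isogeny, $X$ is a product indexed by the field factors of $B$.
All factors but one have signature $(\ast,0)$, so they are isogenous to powers of $\mathcal E$.
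The remaining factor is stable under the polarization, so it belongs to an inert index $i$.
The period of $z$ is one of the $e_id_i$ eigenlines $\sigma$ in $V_i\otimes_EC$.

Every element of $V^i$ lifts up to isogeny, and $\Lambda_z$ is self-dual.
Therefore $\Lambda_z[1/\varpi]\cong W_i\oplus V^i=V^{(i)}$.
We fix one such $B$-linear isometry for each $\sigma$ that occurs,
equal to the identity on $V^i$.
By (G4), the map $z\mapsto(\sigma,\Lambda_z)$ is injective.

\begin{theorem}[Intersection of $\ZD(u)$ with a CM point]\label{cm}
For every inert $i$, every eigenline $\sigma\subset V_i\otimes_EC$ and every self-dual
$\Lambda\subset V^{(i)}$, there is a unique CM point $z$ with invariants $(\sigma,\Lambda)$.
For regular $u$ it satisfies
\[ m_z(u)=e_i^{-1}\,\mathsf M_i\one_\Lambda(u). \]
\end{theorem}

\begin{example}[Quasi-canonical lifts]
Let $n=2$, $A=F\times F$ and $\Lambda\cap W_1=W_1^{\ge s}$ with $s$ maximal.
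Take $u_2\in\Lambda$ and $0\le v_1(u)=r<s$.
The formula gives $m_z(u)=(1+q+\dots+q^r)/(q^s+q^{s-1})$,
the known value for a quasi-canonical lift of level $s$ \cite{KR}.
\end{example}

We first prove an inequality, and then deduce equality from a positivity argument.

\subsection{A one-dimensional formal group}
Fix a generator $t$ of $T\mathcal E$, and use it to identify $\Lambda_z$ with $TX$.
Let $\widetilde X=\varprojlim_pX$ be the universal cover.
It depends only on the reduction of $X$, up to isogeny \cite[\S3.1]{SW}.
So each $u\in V$ gives a point $u(t)\in\widetilde X(O_C)$, and hence a point of $X(O_C)$.

Let $\Lie_1\subset\Lie X\otimes C$ be the line on which $O_E$ acts through conjugation.
By \cite[Theorem B]{SW}, the pair $(TX,\Lie_1)$ defines a one-dimensional $p$-divisible group $H$
over $O_C$, with a map $H\to X$.
Its generic fibre is $\log^{-1}(\Lie_1)\subset X_\eta$.
For $w\in H(O_C)$, let $v_H(w)$ be the valuation of the coordinate of $w$
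if $w$ lies in the formal group $H^\circ$, and $0$ otherwise.

\begin{lemma}\label{shift}
The points $u(t)$ lie in $H(O_C)$. There is a constant $\theta\ge0$ such that
\[ m_z(u)=\max\big(0,\;v_H(u(t))-\theta\big)\qquad\text{for all }u\in V. \]
\end{lemma}
\begin{proof}
Consider extensions $0\to X\to Y\to\mathcal E\to0$ of strict $O_F$-modules with $O_E$-action,
over Artinian local rings, together with a splitting $s_0$ over $\mathbb F$.
By Grothendieck--Messing theory \cite{ACZ}, their lifts along a square-zero ideal $\mathfrak a$
form a torsor under $\Hom_{O_E}(\Fil\mathcal E,\Lie X)\otimes\mathfrak a$.
This $\Hom$ has rank one, and $O_E$ acts on it through conjugation.
So, under the Baer sum, these extensions form a one-dimensional formal group $\mathbf G$.
We base change it to $O_C$.

For $u\in\Hom_{O_E}(\mathbb E,X_{\mathbb F})$, let $[u]\in\mathbf G(O_C)$ be
$X\times\mathcal E$ with the splitting $(u,1)$.
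It vanishes modulo an ideal exactly when $u$ lifts modulo that ideal.
So the coordinate of $[u]$ has valuation $m_z(u)$.

For any extension $Y$, the image of $s_0(t)\in\widetilde Y$ in $Y$ lies in $X$.
As in Serre--Tate theory, this defines an $O_E$-linear homomorphism
$\beta\colon\mathbf G\to X$, and $\beta([u])=u(t)$.
Its derivative lands in $\Lie_1$, so $\beta$ factors through $H^\circ$.
Since a multiple of any $u\in V$ is a homomorphism over $\mathbb F$, the first assertion follows.

Suppose $\beta(Y)=u(t)$ for some $Y\in\mathbf G(O_C)$ and $u\in V$.
Then the quasi-homomorphism $s=s_0-u$ induces a map
$\widetilde{\mathcal E}\to\widetilde Y$ carrying $T\mathcal E$ into $TY$.
The quasi-logarithm of the Tate module spans the Hodge filtration,
by \cite[\S3.2]{SW} and the Hodge--Tate sequence.
So $s$ respects Hodge filtrations, and lifts up to isogeny.
As it is integral on Tate modules, it is a homomorphism, and it splits $Y$.
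Thus $u=s_0-s$ is a homomorphism over $\mathbb F$, and $Y=[u]$.

Taking $u=0$ shows that $\beta$ is injective on the open unit disc.
So it adds a constant $\theta\ge0$ to valuations, and its image is $\{v_H>\theta\}$.
This proves the formula when $u$ is a homomorphism over $\mathbb F$.
For other $u$ we have $m_z(u)=0$, and $u(t)$ is not in the image of $\beta$.
\end{proof}

\subsection{Calculation of the valuations}
\begin{lemma}\label{vH}
For $u=u_i+u^i$ with $u_i\ne0$,
\[ v_H(u(t))=\frac1{e_i(1+q_i^{-1})}\sum_{r\le v_i(u)}q_i^r
\int_{W_i^{\ge r}}\one_{\Lambda_z}(x+u^i)\,dx. \]
\end{lemma}
\begin{proof}
The universal cover of $H$ has $O_C$-points $\widetilde W\oplus V^i$,
where $\widetilde W$ belongs to $H^\circ$.
We regard $W_i$, and $V_i$ via $u\mapsto u(t)$, as subspaces of $\widetilde W$.
The group $H^\circ$ has dimension one and rational Tate module $W_i$.
So it is isogenous to the Lubin--Tate group of $B_i$.

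Let $\mathbf B$ be the Fargues--Fontaine ring of $(A_i,C^\flat)$, with Frobenius $\varphi$.
By \cite[\S4.4]{FF}, $\widetilde W=\mathbf B^{\varphi^2=\pi_i}$ consists of the elements
$w=\sum_{j\in\mathbb Z}[\alpha^{q_i^{-2j}}]\pi_i^j$ with $\alpha\in\mathfrak m_{C^\flat}$.
The function $\nu(w)=v(\alpha)$ is ultrametric and satisfies
\[ \nu(\varphi w)=q_i\,\nu(w),\qquad \nu(bw)=q_i^{2v_{B_i}(b)}\nu(w)\quad(b\in B_i^\times). \]
When $\nu(w)$ is close to $0$, it is the valuation of the image of $w$ in the Lubin--Tate group.

Let $x\in W_i$ and $u\in V_i$ be nonzero. We compare $\nu(x)$ with $\nu(u)$.
The $i$th factor of $X$ defines a line bundle on the Fargues--Fontaine curve of $B_i$,
whose sections are the points of its universal cover \cite[\S5.1]{SW}.
It contains the degree one line bundle defined by $H^\circ$.
The polarization gives it a Hermitian form relative to the double cover of the curve of $A_i$,
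with values in a line bundle.
The forms on $W_i$ and on $V_i$ are both defined by adjunction for the polarizations of
$X$ and $\mathcal E$.
So the values of this form on the sections $x$ and $u$ are $\xi(x)$ and $\xi(u)$ times the same
nonzero section, which comes from pairing $t$ with itself.
Hence the rational function $u/x$ has norm $\xi(u)/\xi(x)$. In other words,
\[ u\,\varphi(u)=\frac{\xi(u)}{\xi(x)}\,x\,\varphi(x). \]
By graded factoriality \cite[Th\'eor\`eme 6.2.1]{FF}, either $u=bx$ or $u=b\varphi(x)$
with $b\in B_i^\times$.
The first is impossible, since $v_i(u)-v_i(x)$ is odd.
In the second case $\xi(u)/\xi(x)=b\bar b\pi_i$, so
$\nu(u)/\nu(x)=q_i^{v_i(u)-v_i(x)}$.
In particular $\nu(u)\ne\nu(x)$, and
\begin{equation}\label{nu}
\nu(u-x)=\text{const}\cdot q_i^{\min(v_i(u),v_i(x))}
=\text{const}\cdot\sum_{r\le\min(v_i(u),v_i(x))}q_i^r .
\end{equation}

Now let $u=u_i+u^i$.
Choose an $O_{B_i}$-lattice $L\subset\Lambda_z\cap W_i$,
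and write $H^\circ$ as a quotient of the Lubin--Tate group $\widetilde W/\pi_i^jL$.
The valuation of a point of a quotient is the sum of the valuations of its preimages \cite{Lub}.
For large $j$ this gives
\[ v_H(u(t))=\text{const}\cdot\int_{W_i}\nu(u_i-x)\,\one_{\Lambda_z}(x+u^i)\,dx . \]
(Both sides vanish if $u(t)\notin H^\circ$.)
With \eqref{nu}, this proves the lemma up to a constant factor.
For small $u\in V_i$, replacing $u$ by $\varpi u$ increases $v_H$ by $1$.
By \eqref{balls}, it increases the sum over $r$ by $e_i(1+q_i^{-1})$.
This determines the constant.
\end{proof}

\subsection{Proof of Theorem~\ref{cm}}
Let $z$ be a CM point. Define lattices in $V$ by
\[ L_r=V_i^{\ge r}\oplus\{u^i\mid x+u^i\in\Lambda_z\text{ for some }x\in W_i^{\ge r}\}. \]
Lemma~\ref{vH} says that $v_H(u(t))=\sum_{r\in\mathbb Z}c_r\one_{L_r}(u)$ with constants $c_r>0$.
By \eqref{M}, the terms with $r\ge0$ add up to $e_i^{-1}\mathsf M_i\one_{\Lambda_z}(u)$.

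Since $\Lambda_z$ is self-dual, \eqref{balls} gives $L_{-1}^\vee=L_0\subset L_{-1}$.
As $V^-$ has no self-dual lattice, $L_{-1}$ is not integral.
So it contains a regular $u$ with $Q(u)\notin O_F$, and this $u$ has $m_z(u)=0$.
Lemma~\ref{shift} now gives $\theta\ge\sum_{r<0}c_r$, and therefore
\begin{equation}\label{ineq}
m_z\le e_i^{-1}\mathsf M_i\one_{\Lambda_z}.
\end{equation}

Given $(\sigma,\Lambda)$, choose $g_0\in B$ of norm one that generates $B$
and is so close to $1$ that $g_0\Lambda=\Lambda$.
Work in the untwisted case with $f$ the unit element, and put
\[ \Delta=\Hor(g_0,\cdot)-\sum_zf(\Lambda_z,g_0)\,m_z . \]
As there are $e_id_i$ eigenlines for each $i$, $\Delta$ is a sum over all pairs
$(\sigma',\Lambda')$ with $g_0\Lambda'=\Lambda'$.
The term of a pair is $e_i^{-1}\mathsf M_i\one_{\Lambda'}-m_z$ if the pair comes from a point $z$,
and $e_i^{-1}\mathsf M_i\one_{\Lambda'}$ if it does not.
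By \eqref{ineq}, all terms are nonnegative.

Theorem~\ref{main} is known in the untwisted case for the unit element \cite{Zha21,MZ,ZZ1}.
So Propositions~\ref{ana} and~\ref{geo} show that $\Delta$ is a series of sign $-$.
For every lattice $L$ we get $\int_L\Delta=-\Vol(L)\int_{L^\vee}\Delta$.
Hence $\Delta=0$, and every term vanishes.
Since $\mathsf M_i\one_\Lambda$ is positive near $0$, the pair $(\sigma,\Lambda)$ comes from a point,
and \eqref{ineq} is an equality for it. \qed

\section{Proof of Theorem~\ref{main}}\label{s:proof}
Put $D(g,u)=\Int((g,u),f)-\mathcal A(g,u)$. We check the conditions of Theorem~\ref{rigid}.

Conditions (1) and (2) hold for $\Int$ by Lemma~\ref{geomove}.
They hold for $\mathcal A$ because $\phi$ has compact support,
and because moves preserve both the orbital integral and $\omega$.

Let $g$ be generic.
By Theorem~\ref{cm}, the first sum in \eqref{decomp} is $\Hor(g,u)$.
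So Propositions~\ref{ana} and~\ref{geo} show that $D(g,\cdot)$ is a series of sign $-$,
which is condition (3). Hence $D=0$. \qed

\section{Singular vectors and the proof of Theorem~\ref{sing}}\label{s:sing}
Let $(g,u)$ be as in Theorem~\ref{sing}. Each $u_i$ is then zero or has $\xi(u_i)\ne0$.
Let $I=I^{\rm in}\sqcup I^{\rm sp}$ be the set of inert and split indices with $u_i=0$.
Let $\Gamma_u\subset\Gamma$ be the stabilizer of $u$; it is generated by the factors in $I^{\rm sp}$.

\subsection{The intersection number}
By Grothendieck--Messing theory, the line bundle $\mathcal L=\Hom_{O_E}(\Fil\mathcal E,\Lie X)$
restricts to the normal bundle of every $\ZD(w)$.
Following \cite{How19}, we give $\ZD(0)$ the class $1-[\mathcal L^{-1}]$.
Its intersection number with a sheaf $\mathcal G$ as in (G3) is $\Psi_{\mathcal G}(0)$.

Let $z$ be a CM point belonging to $i$.
The obstruction to lifting is a map $\alpha_z\colon V\to\mathcal L_z\otimes C$
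that factors through $V_i$.
For small $w$, the valuation of $\alpha_z(w)$ relative to $\mathcal L_z$ is $m_z(w)$.
Give $\mathcal L_z\otimes C$ the norm with $\|\alpha_z(w)\|=q^{-v_i(w)/2e_i}$.
The degree of $\mathcal L_z$ for this norm is
\begin{equation}\label{height}
\widehat\deg\,\mathcal L_z=m_z(w)-\frac{v_i(w)}{2e_i}\qquad(w\text{ small},\ w_i\ne0).
\end{equation}
Put $\widehat m_z(u)=\widehat\deg\,\mathcal L_z$ if $z$ lies in $\ZD(u)$,
and $\widehat m_z(u)=m_z(u)$ otherwise.
This is a local form of the treatment of improper intersections by adjunction, as in \cite{How12}.
Using the decomposition of $[\mathcal F_g]$ from Proposition~\ref{geo},
we define the degree of the intersection modulo $\Gamma_u$ as
\[ \Int((g,u),f)=\sum_{z\bmod\Gamma_u}f(\Lambda_z,y)\,\widehat m_z(u)
+\sum_{\lambda\in\Gamma/\Gamma_u}\Psi_{\mathcal G}(\lambda u). \]
Both sums are finite.
The proof below shows that the result does not depend on the choice of $\mathcal G$.

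\subsection{The orbital integral}
For $\kappa\subset I$, let $(a_\kappa,b_\kappa)\in A^2$ have components $(0,1)$ for $i\in\kappa$
and $(1,\xi(u_i))$ for $i\notin\kappa$. Put
\[ O_\kappa(s)=\omega_0\prod_{i\notin I}q_i^{-sv_i(u)/2}\cdot
\Orb((\gamma,a_\kappa,b_\kappa),\phi,s). \]
When the lattice sum is unfolded as in \eqref{torus}, it becomes a Tate integral in each
variable $i\in I$. Each of these is understood as a rational function of $q^s$.
With $\epsilon_\kappa=\prod_{i\in\kappa\cap I^{\rm in}}\epsilon_i$, define
\[ \Orb^{\rm sing}((g,u),\phi,s)=\prod_{i\in I^{\rm sp}}(1-q_i^s)
\sum_{\kappa\subset I^{\rm in}}\epsilon_\kappa\,O_\kappa(s). \]
The prefactor cancels the poles of the Tate integrals at $s=0$.
If $I$ is empty, this function is $J(\xi(u),s)$, and we recover Theorem~\ref{main} for generic $g$.

\begin{example}
Let $n=1$ and $u=0$, and let $f$ be the unit element and $y$ a unit.
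Then $m_z(w)=(v(Q(w))+1)/2$, so $\Int((g,0),f)=1/2$. On the other side,
\[ \Orb^{\rm sing}((g,0),\phi,s)=\frac1{1+q^s}-\frac1{1+q^{-s}}, \]
whose derivative at $0$ is $-\frac12\log q$.
\end{example}

\subsection{Conclusion}
Take $w=\sum_{i\in I}w_i$ small, with $u+w$ regular, and put $r_i=v_i(w)$.
For $i\in I^{\rm sp}$ write $w_i=(w_i',w_i'')$.
Let $S_i$ be the operator on functions of $w$ that replaces $w_i''$ by $\pi_iw_i''$.
Put $\nabla=\prod_{i\in I^{\rm sp}}(S_i-1)$.
We apply $\nabla$ to Theorem~\ref{main} at $(g,u+w)$.

\emph{The geometric side.}
By \eqref{decomp}, $\Int((g,\cdot),f)$ is the sum over $\Gamma$ of a compactly supported function
that is uniformly locally constant in the split variables.
For a Schwartz function $\Psi$ on $A_i^2$ and small $w_i$, telescoping gives
\[ (S_i-1)\sum_{j\in\mathbb Z}\Psi(\pi_i^jw_i',\pi_i^{-j}w_i'')=\Psi(0,0). \]
So $\nabla$ sets the split components of $w$ to zero and replaces $\Gamma$ by $\Gamma/\Gamma_u$.
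The function $m_z$ is ultrametric.
Hence for small $w$ we have $m_z(u+w)=m_z(w)$ if $z$ lies in $\ZD(u)$,
and $m_z(u+w)=m_z(u)$ otherwise.
By \eqref{height}, $\nabla\Int((g,u+w),f)$ is an affine function of $(r_i)_{i\in I^{\rm in}}$
with constant term $\Int((g,u),f)$.

\emph{The analytic side.}
For small $\xi\in A_i$ we have the standard germ expansion
\begin{multline*}
\int_{ab=\xi}\Phi(a,b)\,\eta(a)|a/b|^{-s/2}d^\times a\\
=|\xi|^{s/2}\int\Phi(a,0)\,\eta(a)|a|^{-s}d^\times a
+\eta(\xi)|\xi|^{-s/2}\int\Phi(0,b)\,\eta(b)|b|^{s}d^\times b .
\end{multline*}
It follows by summing geometric series for the two families in the proof of Lemma~\ref{rankone}.
Applying it to \eqref{torus} for each $i\in I$ gives
\[ J(\xi(u+w),s)=\sum_{\kappa\subset I}\epsilon_\kappa
\prod_{i\in\kappa}q_i^{sr_i/2}\prod_{i\in I\setminus\kappa}q_i^{-sr_i/2}\cdot O_\kappa(s). \]
Let $\nabla_s=\prod_{i\in I^{\rm sp}}\big(q_i^{s(r_i+1)/2}S_i-q_i^{s(r_i+2)/2}\big)$.
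Its $i$th factor kills $q_i^{sr_i/2}$ and sends $q_i^{-sr_i/2}$ to $1-q_i^s$. Hence
\[ \nabla_sJ=\prod_{i\in I^{\rm sp}}(1-q_i^s)\sum_{\kappa\subset I^{\rm in}}\epsilon_\kappa
\prod_{i\in\kappa}q_i^{sr_i/2}\prod_{i\in I^{\rm in}\setminus\kappa}q_i^{-sr_i/2}\cdot O_\kappa(s). \]
Since $J(\xi(u+w),0)=0$, the derivative of the left side at $s=0$ is
$-\log q\cdot\nabla\mathcal A(g,u+w)$.
The derivative of the right side is an affine function of $(r_i)_{i\in I^{\rm in}}$.
Its constant term is the derivative of $\Orb^{\rm sing}$ at $s=0$.

By Theorem~\ref{main}, $\nabla\Int=\nabla\mathcal A$ for all large $r_i$ of the appropriate parities.
Comparing constant terms proves Theorem~\ref{sing}. \qed

\end{document}
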